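\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{definition}
\newtheorem{exam}[equation]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\para}{\par\medskip\noindent\refstepcounter{equation}\textbf{(\theequation)}\ }

\begin{document}
\title{Entire curves in affine log Calabi-Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the complement of a log canonical anticanonical divisor in a complex Fano manifold contains a dense entire curve, as conjectured by Campana. The same holds in every rationally connected projective manifold, provided that the complement is affine. In fact, holomorphic maps from open Riemann surfaces to these varieties satisfy Runge approximation with jet interpolation. The main ingredient is the fact that every boundary component dominates the quotient by chains of punctured affine lines.
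\end{abstract}

\maketitle

\section{Introduction}

\para The behaviour of entire curves in a complex algebraic variety is expected to be governed by its canonical bundle. The conjectures of Green--Griffiths and Lang assert that a variety of log general type has no Zariski dense entire curve. Campana has proposed an exact criterion: a smooth quasi-projective variety should contain a dense entire curve if and only if it is \emph{special} \cite{Ca04,Ca11}. Varieties of logarithmic Kodaira dimension zero are special, and they form the borderline case of the conjecture. The basic open examples are the \emph{log Calabi-Yau varieties} $U=X\setminus D$, where $X$ is a projective manifold and $D$ is an anticanonical divisor with mild singularities. The affine ones include the complements of smooth anticanonical divisors in Fano manifolds, which carry the complete Ricci-flat metrics of Tian and Yau \cite{TY}, and varieties with maximal boundary that appear in mirror symmetry \cite{GHK,KY}.

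\para Much is known for surfaces and for compact varieties with many rational curves. Buzzard and Lu showed that the complement of a smooth plane cubic is dominated by $\C^2$ \cite{BL}, and a recent preprint proves that all K3 surfaces are Oka manifolds \cite{OAI}. In arbitrary dimension, Campana and Winkelmann constructed dense entire curves in rationally connected projective manifolds \cite{CW}; approximation of holomorphic curves in such manifolds is studied in \cite{Go,BW}. Alarc\'on and Forstneri\v{c} introduced the class of \emph{Oka-1 manifolds}, for which maps from open Riemann surfaces satisfy the theorems of Runge and Weierstrass, and gave sufficient conditions in terms of dominability \cite{AF}.

\para These results do not extend directly to log Calabi-Yau varieties of higher dimension. The construction in \cite{CW} repeatedly attaches and smooths rational curves, whereas a very general point of $U$ lies on no complete rational curve in $U$, and not even on an affine line. If $U$ contains an open algebraic torus then it obviously has dense entire curves, but $U$ need not be rational, even when its boundary is maximal \cite{Ka}. To our knowledge, Campana's conjecture was open for complements of smooth or normal crossings anticanonical divisors in Fano manifolds of dimension at least three.

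\para This paper proves the conjecture whenever $X$ is rationally connected, $(X,D)$ is log canonical and $U$ is affine. This covers all log canonical anticanonical divisors in all Fano manifolds. We show that holomorphic maps from any open Riemann surface to $U$ satisfy Runge approximation with jet interpolation (Theorem \ref{thm:main}). Hence $U$ is an Oka-1 manifold, and every countable subset of $U$ lies on an entire curve (Corollary \ref{cor:main}). We first approximate by a map to $X$, and then push this map off $D$ along chains of curves $\Gm\to U$. This is possible because every component of $D$ dominates the quotient of $U$ by such chains (Theorem \ref{thm:horizontal}), which is our main geometric result.

The quotient is constructed as in the work of Campana \cite{Ca81} and Koll\'ar \cite[IV.4]{Ko}. The use of the volume form in Proposition \ref{prop:nopole} is adapted from the theory of skeletal curves of Keel and Yu \cite{KY}. The analytic part rests on Forstneri\v{c}'s method of gluing sprays \cite[Ch.~5]{Fo}.

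\subsection*{Preliminaries and notation}

\para \label{p:setup} Varieties are irreducible and, unless stated otherwise, defined over $\C$. Throughout the paper, $X$ is a smooth projective rationally connected variety of dimension $n\geq 1$, and $D\in|-K_X|$ is a divisor such that
\begin{itemize}
\item the pair $(X,D)$ is log canonical;
\item the variety $U=X\setminus D$ is affine.
\end{itemize}
The first condition implies that $D$ is reduced, and it holds if $D$ is reduced with normal crossings. If $X$ is Fano, then $X$ is rationally connected \cite[V.2.13]{Ko} and the second condition is automatic. We fix a closed embedding $(g_1,\ldots,g_N)\colon U\to\A^N$.

\para \label{p:poles} Let $\Omega$ be a rational $n$-form on $X$ with divisor $-D$. Let $Y$ be a smooth $n$-dimensional variety over an extension field $\kappa$ of $\C$, and let $Y\dashrightarrow X_\kappa$ be a dominant rational map. In a finite extension of function fields, log discrepancies get multiplied by ramification indices (see the proof of \cite[5.20]{KM}). Thus the pullback of $\Omega$ to $Y$ has at most simple poles, and it has a simple pole along every divisor that dominates a component of $D_\kappa$.

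\para \label{p:free} A morphism $\varphi\colon\PP^1\to X$ is \emph{free} if $\varphi^*T_X$ is nef, and \emph{very free} if $\varphi^*T_X$ is ample. We use the following facts from \cite[II.3 and IV.3.9]{Ko}. At a free morphism $\varphi$, the scheme $\mathrm{Mor}(\PP^1,X)$ is smooth of dimension $n-\deg\varphi^*K_X$, and the evaluation maps are smooth. A general deformation of $\varphi$ therefore avoids any given subset of codimension two, and is transversal to $D$. At a very free morphism, evaluation at two distinct points is smooth. Every point of $X$ lies on a very free curve.

\para A compact subset $K$ of an open Riemann surface $R$ is \emph{Runge} if $R\setminus K$ has no relatively compact component. Functions holomorphic near such a set are uniform limits on $K$ of holomorphic functions on $R$ \cite{BS}. Every Runge compact set has a basis of neighbourhoods that are smoothly bounded Runge compact sets.

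\para \label{p:spray} Let $L\subset R$ be compact, let $\varphi$ be a holomorphic map from a neighbourhood of $L$ to $X$, and let $P\subset L$ be a finite set at whose points we want to preserve jets of some fixed order. There exist a neighbourhood $L'$ of $L$, a ball $W$ around $0$ in a complex vector space, and a holomorphic map $\widetilde F\colon L'\times W\to X$ that is a submersion in the variable $w\in W$ and satisfies $\widetilde F(\cdot,0)=\varphi$. This is standard: one composes flows of vertical vector fields on a Stein neighbourhood of the graph of $\varphi$ \cite[\S5.10]{Fo}. Choose $g\in\cO(R)$ that vanishes exactly on $P$, to high order, with $|g|<1$ near $L$. We call
$$F(z,w)=\widetilde F(z,g(z)w)$$
a \emph{spray around $\varphi$ fixing $P$}. It is a submersion in $w$ when $z\notin P$. For every holomorphic $W$-valued map $\alpha$, the map $z\mapsto F(z,\alpha(z))$ has the same jets as $\varphi$ on $P$.

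\para \label{p:sard} Let $S$ be a piecewise smooth manifold of real dimension $d$, let $Y$ be a smooth variety, and let $\Phi\colon S\times W\to Y$ be a piecewise smooth map that is a submersion in $w$. If $B\subset Y$ is Zariski closed and $2\,\mathrm{codim}(B)>d$, then $\Phi(S,w)\cap B=\emptyset$ for almost all $w$, by Sard's theorem.

\section{Chains of punctured affine lines}

\para \label{p:quotient} A \emph{covering family} is a dominant morphism $e\colon T\times\Gm\to U$, where $T$ is a variety. We say that $f\in\C(X)$ is \emph{invariant} if $e^*f\in\C(T)$ for every covering family. The invariant functions form a subfield of $\C(X)$. It is algebraically closed in $\C(X)$, because $\C(T)$ is algebraically closed in $\C(T\times\Gm)$. We choose a smooth variety $Z$ with this function field, and obtain a dominant rational map
$$\pi\colon X\dashrightarrow Z$$
with geometrically irreducible generic fiber. Let $X^o$ be the open subset of $X$ where $\pi$ is defined and smooth. Then $X^o\times_ZX^o$ is a smooth, irreducible, locally closed subvariety of $X\times X$. We are free to shrink $Z$.

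\begin{definition}\label{def:chain}
A \emph{family of chains} consists of a smooth variety $Q$, smooth morphisms $p_0,\ldots,p_m\colon Q\to X$, morphisms $e_1,\ldots,e_m\colon Q\times\Gm\to X$ and invertible functions $\lambda_1,\ldots,\lambda_m$ on $Q$ such that
$$e_j(q,1)=p_{j-1}(q),\qquad e_j(q,\lambda_j(q))=p_j(q)$$
for all $j$ and $q$. It is a family of chains \emph{in $U$} if all the $p_j$ and $e_j$ take values in $U$. We denote by $\Gamma(Q)$ the closure of the image of $(p_0,p_m)\colon Q\to X\times X$.
\end{definition}

\begin{exam}\label{ex:rc}
Let $Q$ be a component of the space of very free morphisms $q\colon\PP^1\to X$. Set $m=1$, $e_1(q,u)=q(u)$ and $\lambda_1=-1$. By \eqref{p:free}, this is a family of chains with $\Gamma(Q)=X\times X$.
\end{exam}

\begin{prop}\label{prop:chains}
There exists a family of chains $Q$ in $U$ such that $\Gamma(Q)$ is the closure of $X^o\times_ZX^o$.
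\end{prop}
\begin{proof}
For any family of chains in $U$, the morphisms $e_j$ are covering families. Thus $\pi\circ p_0=\pi\circ p_m$, and $\Gamma(Q)$ lies in the closure of $X^o\times_ZX^o$. Among the families in $U$ for which $\Gamma(Q)$ contains the diagonal, choose one such that $\Gamma=\Gamma(Q)$ has maximal dimension. Such families exist: take $Q=U$ and $m=0$. For $y\in X$, set $\Gamma_y=\{x\in X\,|\,(x,y)\in\Gamma\}$.

Let $e\colon T\times\Gm\to U$ be a covering family, and let $V\subset T\times\Gm$ be the dense open subset where $e$ is smooth. Every component $Q'$ of the fiber product of $p_m\colon Q\to U$ and $e\colon V\to U$ is smooth over $Q$, and hence dominates $Q$. Over $Q'\times\Gm$, we prolong our chains by setting
$$e_{m+1}((q,\tau,b,\lambda),u)=e(\tau,bu),\qquad \lambda_{m+1}(q,\tau,b,\lambda)=\lambda.$$
The new end point $p_{m+1}$ agrees with $p_m$ where $\lambda=1$. So it is dominant, and we get a family of chains $Q''$ in $U$ on a dense open subset of $Q'\times\Gm$, with $\Gamma(Q'')\supset\Gamma$. By maximality, $\Gamma(Q'')=\Gamma$.

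For general $y$, the set $p_0(p_m^{-1}(y))$ is dense in $\Gamma_y$. Letting $Q'$ run through all the components, we find that $\Gamma_{e(\tau,b)}\subset\Gamma_{e(\tau,b')}$ for general $(\tau,b,b')$, and equality holds by symmetry. It follows that the rational map from $U$ to the Hilbert scheme of $X$ that sends $y$ to the reduced scheme $\Gamma_y$ is constant along the general member of every covering family. Therefore it factors through $\pi$. For a general point $(y',y)$ of $X^o\times_ZX^o$, we now have $y'\in\Gamma_{y'}=\Gamma_y$, which means that $(y',y)\in\Gamma$.
\end{proof}

\begin{lemma}\label{lem:noline}
Let $e\colon T\times\A^1\to U$ be a dominant morphism, where $T$ is a variety. Then $e$ is constant on every line $\{\tau\}\times\A^1$.
\end{lemma}
\begin{proof}
Otherwise, at a general point, the differential of $e$ is surjective and non-zero in the direction of $\A^1$. Replacing $T$ by a smooth subvariety of dimension $n-1$, we may assume that $e$ is generically \'etale. The form $e^*\Omega$ is then non-zero and regular on $T\times\A^1$, with at most a simple pole along $T\times\{\infty\}$, by \eqref{p:poles}. This is impossible, because $\omega_{\PP^1}(\infty)$ has no non-zero sections.
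\end{proof}

\section{Invariant functions along the boundary}

\para We fix a prime component $E$ of $D$ and a non-zero invariant function $f$. In this section we will show that $\ord_Ef=0$. To this end, we study the logarithmic derivative of $f$ along a rational curve, while the points where the curve meets $D$ move around in $\PP^1$. This derivative satisfies an integral equation whose coefficients vanish when those points gather in two places, and are regular along $E$. We will then let the point where the derivative is taken approach $E$.

\para \label{p:M} Take a very free curve through a point of $E$. A general deformation through that point is not contained in $D$, so the curve has positive intersection number with $E$. Let $k\geq1$ be its intersection number with $D$. Consider the tuples $(\varphi,\theta_1,\ldots,\theta_k)$, where $\varphi\colon\PP^1\to X$ is free and the $\theta_i$ are distinct points of $\PP^1$ such that
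$$\varphi^*D=\theta_1+\ldots+\theta_k,\qquad\varphi(\theta_1)\in E.$$
By \eqref{p:free}, they form a non-empty smooth scheme of dimension $n+k$. We fix a connected component $H$. It is preserved by the action of $\mathrm{PGL}_2$ by reparameterization. We denote its points simply by $\varphi$.

Let $u$ be the affine coordinate on $\PP^1$, and let $M\subset H$ be the open subset where $\varphi(0)\in U$. On $M$, we set $x=\varphi(0)$ and $t_i=1/\theta_i\in\A^1$. Choose $r$ such that the coordinates $g_l$ on $U$ have poles of order at most $r$ along $D$. Then we can write
\begin{equation}\label{eq:coords}
g_l(\varphi(u))=\frac{g_l(x)+c_{l,1}u+\ldots+c_{l,rk}u^{rk}}{\prod_{i=1}^k(1-t_iu)^r}.
\end{equation}
This defines an injective morphism $(x,t,c)\colon M\to U\times\A^k\times\A^{Nrk}$. Let $\overline M$ be the closure of its image; it is birational to $M$. The functions \eqref{eq:coords} satisfy the equations of $U$ at every point of $\overline M$. Thus each point of $\overline M$ defines a morphism
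$$\varphi\colon\PP^1\setminus\{1/t_1,\ldots,1/t_k\}\to U$$
with $\varphi(0)=x$.

\begin{lemma}\label{lem:finite}
There exists a dense affine open subset $U_1$ of $U$ over which the morphism $(x,t)\colon\overline M\to U\times\A^k$ is finite and surjective.
\end{lemma}
\begin{proof}
The points of $\overline M$ with $t=0$ define morphisms $\A^1\to U$. By Lemma \ref{lem:noline}, we have $c=0$ on every component of $\overline M\cap\{t=0\}$ that dominates $U$. Choose $U_1$ disjoint from the images of the other components, and let $B$ be the coordinate ring of $\overline M\times_UU_1$. It has dimension $n+k$, since $M$ dominates $U$.

Rescaling $u$ defines a grading on $B$ in which $\cO(U_1)$, $t_i$ and $c_{l,j}$ have degrees $0$, $1$ and $j$, respectively. The $c_{l,j}$ are nilpotent in $B/(t_1,\ldots,t_k)$, so that this ring is finite over $\cO(U_1)$. By the graded Nakayama lemma, $B$ is finite over $\cO(U_1)[t_1,\ldots,t_k]$. Surjectivity follows by comparing dimensions.
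\end{proof}

\para We shrink $U_1$ so that $f$ is invertible on it. By \eqref{eq:coords}, the function
$$a=\frac{d}{du}\Big|_{u=0}\log f(\varphi(u))$$
belongs to $B$. Since $\cO(U_1)[t]$ is normal, the minimal polynomial of $a$ over $\C(X)(t)$ gives a relation
\begin{equation}\label{eq:integral}
a^d+b_1(x,t)a^{d-1}+\ldots+b_d(x,t)=0,\qquad b_j\in\cO(U_1)[t].
\end{equation}

\begin{lemma}\label{lem:vanish}
Set $t^0=(1,0,\ldots,0)$. Then $b_j(x,t^0)=0$ for all $j$ and all $x\in U_1$.
\end{lemma}
\begin{proof}
Let $T$ be a component of $\overline M\cap\{t=t^0\}$ that dominates $U$. It defines a dominant morphism $T\times(\A^1\setminus\{1\})\to U$, that is, a covering family. As $f$ is invariant, $a$ vanishes on $T$. Thus, for general $x$, the function $a$ vanishes at all points of $\overline M$ above $(x,t^0)$. The ring $B$ is finite over its subring $\cO(U_1)[t][a]$, so every root of \eqref{eq:integral} at $(x,t^0)$ is the value of $a$ at one of these points. Hence all the roots are zero.
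\end{proof}

\begin{prop}\label{prop:nopole}
The coefficients of the polynomials $b_j\in\C(X)[t]$ have no pole along $E$.
\end{prop}
\begin{proof}
Write $\Lambda=\C(H)$. By Lemma \ref{lem:finite}, this is a finite extension of the rational function field $\C(X)(t)=\C(X)(\theta)$. Let $v$ be a valuation on $\Lambda$ that extends the order of vanishing along $E\times\A^k$. It suffices to show that $v(a)\geq0$ for every such $v$, because then $a$ is integral over the local ring of $X\times\A^k$ along $E\times\A^k$.

For $s\in\C$, let $\tau_s$ be the automorphism of $H$ that sends $\varphi(u)$ to $\varphi(u+s)$; it replaces $\theta_i$ by $\theta_i-s$. This action identifies the open subset $\{\theta_1\neq\infty\}$ of $H$ with $\{\theta_1=0\}\times\A^1$. Therefore $\Lambda=\Lambda_0(\theta_1)$, where the fixed field $\Lambda_0$ has transcendence degree $n$ over
$$\kappa=\C(\theta_2-\theta_1,\ldots,\theta_k-\theta_1).$$
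Let $\delta$ be the $\Lambda_0$-derivation of $\Lambda$ with $\delta\theta_1=-1$, and write $\ev_s(\varphi)=\varphi(s)$. Then
$$a=\delta(\ev_0^*f)/\ev_0^*f.$$

We claim that the relative volume form $\ev_s^*\Omega\in\Omega^n_{\Lambda/\C(\theta)}$ does not depend on $s$. A tangent vector at $\varphi$ to a fiber of $\theta\colon H\to(\PP^1)^k$ is a section of $\varphi^*T_X$ that is tangent to $D$ at each $\theta_i$. The curve $\varphi$ meets $D$ transversally at smooth points, so this is a section of $\varphi^*T_X(-\log D)$. If $\xi_1,\ldots,\xi_n$ are such sections, then $\Omega(\xi_1,\ldots,\xi_n)$ is a regular function on $\PP^1$, and hence constant. This proves the claim. Since $\ev_s=\ev_0\circ\tau_s$, the element
$$\ev_0^*\Omega\in\Omega^n_{\Lambda/\C(\theta)}=\Omega^n_{\Lambda_0/\kappa}\otimes_{\Lambda_0}\Lambda$$
is fixed by all the $\tau_s$. It thus comes from a non-zero form $\eta\in\Omega^n_{\Lambda_0/\kappa}$.

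Choose a smooth projective $\kappa$-variety $Y$ with function field $\Lambda_0$ such that the divisor of $\eta$ has strict normal crossings support. Then $Y'=Y\times_\kappa\kappa(\theta_1)$ is a model of $\Lambda$ over $\C(\theta)$. By \eqref{p:poles}, the polar divisor $\Delta$ of $\eta$ on $Y'$ is reduced, and $\eta$ has a simple pole along the divisorial valuation $v$. It follows that $v$ is a log canonical place of $(Y',\Delta)$, so that its center is a stratum of $\Delta$. Every stratum is the base change of a stratum on $Y$, because $\kappa(\theta_1)$ is purely transcendental over $\kappa$. We blow up this stratum on $Y$ and repeat the argument. After finitely many steps, the center of $v$ becomes a divisor \cite[2.45]{KM}.

We may therefore assume that $v$ is a multiple of the order of vanishing along the base change of a prime divisor on $Y$. Then $\delta$ preserves the valuation ring of $v$ and kills a uniformizer. Hence $v(\delta h/h)\geq0$ for all $h\in\Lambda^*$, and in particular $v(a)\geq0$.
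\end{proof}

\begin{theorem}\label{thm:horizontal}
Every prime component $E$ of $D$ dominates $Z$. More precisely, $D\setminus X^o$ has codimension at least two in $X$, and this remains true after shrinking $Z$.
\end{theorem}
\begin{proof}
Let $f$ be as above, and let $\varphi$ be a general point of $H$. Then the $\theta_i$ are finite and $\varphi(\PP^1)$ meets $U_1$. By \eqref{p:free} and Proposition \ref{prop:nopole}, the coefficients of the $b_j$ are regular at $\varphi(\theta_1)$, and $f\circ\varphi$ has order $\ord_Ef$ at $\theta_1$. For $s\neq\theta_1$ close to $\theta_1$, the curve
$$u\mapsto\varphi(s+(\theta_1-s)u)$$
is a point of $M$ over $U_1$, at which
$$x=\varphi(s),\qquad t_i=\frac{\theta_1-s}{\theta_i-s},\qquad a=(\theta_1-s)\frac{(f\circ\varphi)'(s)}{(f\circ\varphi)(s)}.$$
As $s$ tends to $\theta_1$, we have $x\to\varphi(\theta_1)$, $t\to t^0$ and $a\to-\ord_Ef$. By Lemma \ref{lem:vanish}, each $b_j(x,t)$ tends to zero. Passing to the limit in \eqref{eq:integral}, we get $\ord_Ef=0$.

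Thus $\ord_E$ is trivial on $\C(Z)$. This means that $\pi$ is defined at the generic point of $E$ and maps it to the generic point of $Z$. The restriction of $\pi$ to $E$ is then smooth at a general point, and so is $\pi$ itself.
\end{proof}

\section{Patching holomorphic maps along arcs}

\para Let $R$ be an open Riemann surface. We will use chains to join two holomorphic maps that are defined on opposite sides of an arc in $R$. We begin with a version of Forstneri\v{c}'s gluing lemma \cite[\S5.9]{Fo}, and include the short proof.

\begin{lemma}\label{lem:glue}
Let $O_1$ and $O_2$ be relatively compact open subsets of $R$ such that $O_1\setminus O_2$ and $O_2\setminus O_1$ have disjoint closures, and set $O_{12}=O_1\cap O_2$. Let $F\colon O_1'\times W\to X$ be holomorphic, where $O_1'$ is a neighbourhood of $\overline{O}_1$ and $W$ is a ball around $0$. Assume that $\partial_wF(z,0)$ is surjective for all $z\in\overline{O}_{12}$, and let $\varepsilon>0$.

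If $G\colon O_2\times W\to X$ is holomorphic and sufficiently close to $F$ uniformly on $O_{12}\times W$, then there exist holomorphic maps $\alpha\colon O_1\to W$ and $\beta\colon O_2\to W$ such that $|\alpha|,|\beta|<\varepsilon$ and $F(z,\alpha(z))=G(z,\beta(z))$ on $O_{12}$.
\end{lemma}
\begin{proof}
Near $\overline{O}_{12}$, the kernel of $\partial_wF(\cdot,0)$ has a holomorphic complement, because open Riemann surfaces are Stein. We apply the implicit function theorem in the directions of this complement. This gives a smaller ball $W_1$, independent of $G$, and a holomorphic map $c$ on $O_{12}\times W_1$ such that
$$F(z,w+c(z,w))=G(z,w).$$
As $G$ approaches $F$, the map $c$ tends uniformly to zero, and so does $\partial_wc$ after shrinking $W_1$.

Let $\chi$ be a smooth function on $R$ that equals $0$ near the closure of $O_1\setminus O_2$ and $1$ near the closure of $O_2\setminus O_1$. The Cauchy kernel of Behnke and Stein \cite{BS} gives a linear solution operator $T$ for $\bar\partial$ on $O_1\cup O_2$ that is bounded in the supremum norm. For a bounded holomorphic vector-valued map $h$ on $O_{12}$, set
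$$\mathcal Ah=\chi h-T(h\,\bar\partial\chi),\qquad\mathcal Bh=(\chi-1)h-T(h\,\bar\partial\chi),$$
where the products are extended by zero. These maps are holomorphic on $O_1$ and $O_2$, respectively. The operators $\mathcal A$ and $\mathcal B$ are bounded, and $\mathcal Ah-\mathcal Bh=h$. If $c$ is small, then $h\mapsto c(\cdot,\mathcal Bh)$ is a contraction of a small ball around zero. For its fixed point $h$, the maps $\alpha=\mathcal Ah$ and $\beta=\mathcal Bh$ have the required properties.
\end{proof}

\para \label{p:cut} Let $L=L_0\cup L_1$ be a union of two compact subsets of $R$. We call $\ell=L_0\cap L_1$ a \emph{cut} if it is a finite union of disjoint piecewise smooth arcs, each of which has a neighbourhood with topological coordinates $(\xi,\zeta)\in[-2,2]^2$ in which
$$L_0=\{\xi\leq0,\ |\zeta|\leq1\},\qquad L_1=\{\xi\geq0,\ |\zeta|\leq1\}.$$
In particular, both ends of each arc lie on the boundary of $L$. These squares can be chosen disjoint and inside any given neighbourhood of $\ell$.

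\begin{prop}\label{prop:patch}
Let $Q$ be a family of chains of length $m\geq1$, and let $Y$ be a smooth dense open subset of $\Gamma(Q)$. Let $\ell=L_0\cap L_1$ be a cut of $L=L_0\cup L_1$. For $i=0,1$, let $F_i\colon L_i'\times W\to X$ be holomorphic, where $L_i'$ is a neighbourhood of $L_i$. Assume that, for all $z$ near $\ell$, the map $w\mapsto(F_0(z,w),F_1(z,w))$ is a submersion from $W$ to $Y$.

Then, for every $\varepsilon>0$, there exist an arbitrarily small open neighbourhood $N$ of $\ell$ and a holomorphic map $\psi$ from a neighbourhood of $L$ to $X$ such that:
\begin{enumerate}
\item near $L_i\setminus N$, we have $\psi(z)=F_i(z,\alpha(z))$, where $\alpha$ is holomorphic and $|\alpha|<\varepsilon$;
\item if $Q$ is a family of chains in $U$, then $\psi(L\cap N)\subset U$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose rational functions on $Q$ that, together with $(p_0,p_m)$, define a dominant and generically finite map $Q\dashrightarrow Y\times\A^r$. It restricts to a finite \'etale morphism from an open subset of $Q$ onto a dense open subset $Y'$ of $Y\times\A^r$. We add $r$ parameters $w'$ to $W$, on which the $F_i$ do not depend. The map $(F_0,F_1,w')$ to $Y\times\A^r$ is a submersion in the parameters. By \eqref{p:sard}, it sends $\ell$ into $Y'$ for some arbitrarily small value of the parameters, which we take as the new origin.

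We shrink $W$ and the squares in \eqref{p:cut}, and denote by $N$ the union of the open squares. Since squares and balls are simply connected, we obtain a holomorphic lift $q$ to $Q$, defined near $\overline N\times\overline W$, such that
$$p_0\circ q=F_0,\qquad p_m\circ q=F_1.$$
The map $q$ is a submersion in the parameters, and hence so is each $p_j\circ q$. Let $\mu_j$ be a holomorphic logarithm of $\lambda_j\circ q$.

Choose closed intervals $I_1,\ldots,I_m$ of positive length, ordered from left to right, and open intervals $J_j\supset I_j$ with disjoint closures contained in $(-1,1)$. Let $O$ be a small neighbourhood of $L$ whose intersection with each set $\{|\xi|\leq1\}$ lies in $\{|\zeta|<3/2\}$. We set
$$O_1=O\setminus\bigcup_j\{\xi\in I_j\},\qquad O_2=O\cap\bigcup_j\{\xi\in J_j\}.$$
Near $\overline{O}_1$, we define $F$ to be $F_0$ on the side of $L_0$ up to $I_1$, to be $p_j\circ q$ between $I_j$ and $I_{j+1}$, and to be $F_1$ on the side of $L_1$ beyond $I_m$.

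The set $\{\xi\in\overline{J_j\setminus I_j},\ |\zeta|\leq3/2\}$ consists of two disjoint closed rectangles in each square, so that it is Runge in $R$. Thus we can find $h_j\in\cO(R)$ that is arbitrarily close to $0$ on the left rectangles and to $1$ on the right rectangles. On the part of $O_2$ where $\xi\in J_j$, we define
$$G(z,w)=e_j\bigl(q(z,w),\exp(h_j(z)\mu_j(z,w))\bigr).$$
This map is holomorphic no matter how large $h_j$ is between the rectangles. By Definition \ref{def:chain}, it is as close to $F$ on $O_{12}\times W$ as we wish. Lemma \ref{lem:glue} now yields a holomorphic map $\psi$ on $O$, equal to $F(z,\alpha(z))$ on $O_1$ and to $G(z,\beta(z))$ on $O_2$. It satisfies (1). It also satisfies (2), because over $N$ both $F$ and $G$ take their values in the images of the $e_j$.
\end{proof}

\section{Approximation and interpolation}

\para We first treat maps to $X$. The next lemma only uses that $X$ is rationally connected; see \cite{Go,BW,AF} for earlier work on statements of this kind.

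\begin{lemma}\label{lem:compact}
Let $K\subset L$ be compact subsets of $R$, with $K$ Runge, and let $P\subset K$ be finite. Every holomorphic map $\varphi$ from a neighbourhood of $K$ to $X$ is a uniform limit on $K$ of holomorphic maps from neighbourhoods of $L$ to $X$ that agree with $\varphi$ to any given order on $P$.
\end{lemma}
\begin{proof}
Let $K'$ be a smoothly bounded Runge compact neighbourhood of $K$ near which $\varphi$ is defined. We may assume that $L$ is smoothly bounded and contains $K'$ in its interior. Decompose $R$ into closed discs with piecewise smooth boundaries, three of which meet at each vertex, in such a way that $K'$ and $L$ are unions of cells.

Since $K'$ is Runge, every cell of $L$ outside $K'$ can be joined to a cell outside $L$ by a sequence of adjacent cells not in $K'$. We add the cells of $L$ to $K'$ one at a time, in order of decreasing length of the shortest such sequence. Each new cell $L_1$ then has a neighbour that has not been added. So its intersection with the union $L_0$ of the previous cells is either empty or a cut.

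It suffices to pass from $L_0$ to $L_0\cup L_1$. If the intersection is empty, we use a constant map near $L_1$. Otherwise, let $F_0$ be a spray fixing $P$ around the map given near $L_0$, and let $F_1$ be a coordinate chart of $X$, independent of $z$, with its own parameters. We apply Proposition \ref{prop:patch} to the chains in Example \ref{ex:rc}, with $N$ disjoint from $K$.
\end{proof}

\begin{prop}\label{prop:runge}
Lemma \ref{lem:compact} remains true if $X$ is replaced by $U$.
\end{prop}
\begin{proof}
Choose rational functions $h=(h_1,\ldots,h_e)$ on $X$, with $e=n-\dim Z$, such that $(\pi,h)\colon X\dashrightarrow Z\times\A^e$ is dominant. This map restricts to a finite \'etale morphism from an open subset $V$ of $X^o\cap U$ onto a dense open subset $V'$ of $Z\times\A^e$. After translating $h$ and shrinking $Z$, we may assume that $V'$ contains $Z\times\{0\}$. By Theorem \ref{thm:horizontal}, the set $D\setminus X^o$ has codimension at least two in $X$.

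We enlarge $K$ and $L$ so that both are smoothly bounded, $P$ lies in the interior of $K$, and $K$ lies in the interior of $L$. By Lemma \ref{lem:compact}, we may assume that $\varphi$ is a holomorphic map from a neighbourhood of $L$ to $X$, with $\varphi(K)\subset U$. Next, we replace $\varphi$ by a nearby member of a spray fixing $P$. By \eqref{p:sard}, we can achieve that $\varphi(L)$ avoids $D\setminus X^o$, that $\varphi(\partial L)$ avoids $D$, and that the image of every component of $L$ meets $V$. Then only finitely many points of $L$ are mapped outside $V$. The points $z_1,\ldots,z_s$ of $L$ that are mapped to $D$ lie in the interior of $L\setminus K$, and their images lie in $X^o$.

Because $K$ is Runge, every component of $L\setminus K$ meets $\partial L$. We can therefore join the points $z_i$ to $\partial L$ by disjoint smooth arcs in $(L\setminus K)\cap\varphi^{-1}(X^o)$. Let $L_1$ be the union of thin disjoint closed discs that are neighbourhoods of these arcs in $L$, and let $L_0$ be the closure of $L\setminus L_1$. Then $L_0\cap L_1$ is a cut, and
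$$K\cap L_1=\emptyset,\qquad\varphi(L_0)\subset U,\qquad\varphi(L_1)\subset X^o.$$

Let $F_0$ be a spray around $\varphi$ over $L$ fixing $P$. For $z$ near $L_1$ and for small $w$ and $w'\in\C^e$, the point $(\pi(F_0(z,w)),w')$ lies in $V'$. The components of $L_1$ are discs, so this map lifts to a holomorphic map $F_1(z,w,w')$ with values in $V$. The pair $(F_0,F_1)$ is a submersion in $(w,w')$ to $Y=X^o\times_ZX^o$, since the morphism $X^o\times_ZV\to X^o\times\A^e$ is \'etale.

We apply Proposition \ref{prop:patch} to the chains in $U$ given by Proposition \ref{prop:chains}, with $N$ disjoint from $K$. The resulting map $\psi$ approximates $\varphi$ on $L_0\setminus N\supset K$ and has the same jets on $P$. It sends $L_0\setminus N$ into $U$ if the approximation is close enough. It sends $L_1\setminus N$ into $V\subset U$, and it sends $L\cap N$ into $U$. Thus $\psi(L)\subset U$.
\end{proof}

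\begin{theorem}\label{thm:main}
Let $X$ be a smooth projective rationally connected complex variety, and let $D\in|-K_X|$ be a divisor such that $(X,D)$ is log canonical and $U=X\setminus D$ is affine. Let $R$ be an open Riemann surface, $K\subset R$ a Runge compact set, and $P\subset R$ a closed discrete set. Fix an integer $k_p\geq0$ for each $p\in P$.

Then every holomorphic map $\varphi$ from a neighbourhood of $K\cup P$ to $U$ is a uniform limit on $K$ of holomorphic maps $R\to U$ that agree with $\varphi$ to order $k_p$ at each $p\in P$.
\end{theorem}
\begin{proof}
Exhaust $R$ by Runge compact sets $K_0\subset K_1\subset\ldots$, each contained in the interior of the next, whose boundaries avoid $P$. We take for $K_0$ a small neighbourhood of $K$, and set $\varphi_0=\varphi$ near $K_0$. Fix $\varepsilon>0$.

Suppose that $\varphi_j$ is a holomorphic map from a neighbourhood of $K_j$ to $U$ with the prescribed jets on $P\cap K_j$. We add to $K_j$ small disjoint closed discs around the points of $P\cap(K_{j+1}\setminus K_j)$, and use the map $\varphi$ on these discs. The union is still Runge. Proposition \ref{prop:runge} gives a holomorphic map $\varphi_{j+1}$ from a neighbourhood of $K_{j+1}$ to $U$ that has the prescribed jets on $P\cap K_{j+1}$ and satisfies
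$$|\varphi_{j+1}-\varphi_j|<2^{-j-1}\varepsilon$$
on $K_j$, with respect to the embedding $U\subset\C^N$. The maps $\varphi_j$ converge locally uniformly on $R$. The limit takes values in the closed subset $U$, has the prescribed jets, and lies within $\varepsilon$ of $\varphi$ on $K$.
\end{proof}

\begin{cor}\label{cor:main}
Let $U$ be as in Theorem \ref{thm:main}; for instance, $U$ can be the complement of any log canonical anticanonical divisor in a Fano manifold.
\begin{enumerate}
\item Every countable subset of $U$ is contained in the image of a holomorphic map $\C\to U$. In particular, $U$ contains an entire curve that is dense in the Euclidean topology.
\item The Kobayashi pseudodistance and the Kobayashi--Royden pseudometric of $U$ vanish identically.
\item The manifold $U$ is Oka-1.
\end{enumerate}
\end{cor}
\begin{proof}
For (1), apply Theorem \ref{thm:main} with $R=\C$ and $P=\mathbb Z$. By the same theorem, every tangent vector of $U$ is tangent to an entire curve; together with (1), this gives (2). By the criterion in \cite[\S2]{AF}, a connected complex manifold is Oka-1 if maps to it can be approximated, with jet interpolation at finitely many points, whenever a compact domain in an open Riemann surface is enlarged by attaching a disc along a boundary arc. The smaller domain is Runge in a neighbourhood of the larger one, so (3) follows from Proposition \ref{prop:runge}.
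\end{proof}

\para The condition that $(X,D)$ is log canonical cannot be dropped. The complement of three concurrent lines in $\PP^2$ fibers over $\PP^1$ minus three points, and every entire curve lies in a fiber. On the other hand, Campana's conjecture predicts dense entire curves also when $U$ is not affine, and we do not prove this. Our proof uses affineness in an essential way only in Section 3, through the finiteness statement in Lemma \ref{lem:finite}.

\end{document}
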